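\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{reftheorem}{Theorem}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Prob}{Prob}
\def\bdry{\partial}
\def\lines{\mathcal{L}}
\def\e{\epsilon}
\def\R{\mathbb{R}}
\def\Hy{\mathbb{H}}
\def\from{\colon\thinspace}

\title{Integrable Measure Equivalence of Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that two word hyperbolic groups that are integrably measure equivalent are quasi-isometric.
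The quasi-isometry is assembled along the JSJ tree, using a rigidity theorem for couplings that preserve a line pattern without cut pairs.
\end{abstract}

\maketitle

\section{Introduction}
Finitely generated groups $G$ and $H$ are \emph{measure equivalent} if they have commuting, measure preserving actions on a measure space, each with a fundamental domain of finite measure.
Such a space is called a \emph{coupling}.
It determines a random map $G\to H$ and a random map $H\to G$.
The coupling is $L^p$ if, for both maps, the distance between the images of two adjacent elements is an $L^p$ random variable.
An $L^1$ coupling is called \emph{integrable}.

Gromov \cite{Gro93} proposed measure equivalence as a measurable counterpart of quasi-isometry.
Neither relation implies the other, but one expects a coupling to retain more geometry as $p$ grows.

\begin{question}\label{question:main}
For which groups, and which $p$, does $L^p$ measure equivalence imply quasi-isometry?
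\end{question}

Delabie, Koivisto, Le Ma\^itre and Tessera \cite[Section~1]{DKLT} note that the implication is unknown in general even for $p=\infty$.

Among hyperbolic groups, answers are known when there is a model space to work with.
For real hyperbolic lattices there is the theorem of Bader, Furman and Sauer:

\begin{reftheorem}[\cite{BFS13}]
A finitely generated group that is integrably measure equivalent to a lattice in $\Isom(\Hy^n)$, $n\geq 3$, is a lattice in $\Isom(\Hy^n)$ modulo a finite normal subgroup.
For $n=2$ the same holds for cocompact lattices.
\end{reftheorem}

For trees, Bowen \cite{Bow17} shows that an integrable orbit equivalence extends to the spaces of ends.
He also shows that an accessible group integrably orbit equivalent to a free group is virtually free.
For other hyperbolic groups, particular invariants have been studied, such as $\ell^p$--cohomology \cite{Das18}.

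We answer Question~\ref{question:main} for the class of all hyperbolic groups.

\begin{maintheorem}
If two hyperbolic groups are integrably measure equivalent, then they are quasi-isometric.
\end{maintheorem}

The theorem fails for $L^p$ couplings when $p<1$, and it fails if only one of the groups is assumed to be hyperbolic, see Section~\ref{sec:examples}.

In Section~\ref{sec:boundary} we reduce to one-ended groups and show that the random maps then extend to homeomorphisms of the boundaries.
These homeomorphisms preserve Bowditch's JSJ tree.
This is not enough, since the topology of the boundary does not determine the quasi-isometry type.
A quasi-isometry has to be built one vertex of the tree at a time.

Each non-elementary vertex group carries a \emph{line pattern} coming from the incident edge groups.
Cashen and Macura \cite{CasMac11} proved that a line pattern in a free group is quasi-isometrically rigid exactly when its decomposition space has no cut pairs.
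Cashen and Martin \cite{CasMar17} reduce the quasi-isometry classification of one-ended hyperbolic groups to the vertex groups, under the assumption that this kind of rigidity holds at every rigid vertex.
They leave open whether it always does.

We avoid that assumption by proving a measured version of it.
Theorem~\ref{theorem:rigidity} says that, in any hyperbolic group, a suitably integrable coupling that preserves a line pattern without cut pairs consists of boundary maps of uniform quasi-isometries.
Moreover, these are uniformly close to similarities along the lines.
The main step is a bound on the mean distortion that is independent of the coupling.
Its closest predecessor is the bound of Lazarovich, Krishna and Mj \cite{LKM26} on the average distortion of commensurations of a residually finite hyperbolic group without cut pairs, which builds on \cite{Laz23}.
We take from that work the principle that distortion should be controlled by counting centers of triangles.
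To pass from a mean bound to a pointwise bound we apply the mean bound to all powers of a self-coupling.

In Section~\ref{sec:assembly} we build the quasi-isometry.
Poincar\'e recurrence forces two rigid vertices that share a line to stretch it by the same factor.
At hanging vertices we discard the given maps and construct new ones with the required stretch factors.

\section{Preliminaries}

\subsection{Hyperbolic Groups}
See \cite{BriHae99} for background.
Hyperbolic groups are non-elementary unless we say otherwise.
The letter $C$ denotes a constant that may change from line to line.

Let $G$ be a hyperbolic group with a word metric $d$.
Write $|x|=d(1,x)$, and $x\sim x'$ if $d(x,x')=1$.
We identify edge paths with their vertex sets.
We write $[a,b]$ for a geodesic, chosen equivariantly when $a,b\in G$, and $(a\cdot b)_x$ for the Gromov product.

For small $\e>0$ the compactification $G\cup\bdry G$ has a visual metric $\rho$, with $\rho(a,b)$ comparable to $e^{-\e(a\cdot b)_1}$ for $a\neq b$.
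Put $\rho_x(a,b)=\rho(x^{-1}a,x^{-1}b)$.
The open $s$--neighborhood of a set with respect to $\rho$ is denoted $N_s$.
A triple of points is \emph{$t$--separated at $x$} if its pairwise $\rho_x$--distances exceed $t$.
We omit ``at $x$'' when $x=1$.
A set is \emph{$\sigma$--connected} if any two of its points are joined within it by a finite sequence with steps of $\rho$--length at most $\sigma$.
The following facts are standard.

\begin{enumerate}
\item[(V1)] For $a\neq b$, $\rho_x(a,b)$ is comparable to $e^{-\e d(x,[a,b])}$.
Hence $[a,b]$ has $\rho$--diameter at most $C\rho(a,b)$, and every $x\in[a,b]$ is within $Ce^{-\e|x|}$ of $a$ or of $b$.
The metrics $\rho$ and $\rho_x$ are bi-Lipschitz, with constant depending on $|x|$.
\item[(V2)] The set of $x$ at which a given triple is $t$--separated has diameter bounded in terms of $t$.
There is a $t_*>0$ such that every triple of distinct boundary points is $t_*$--separated at some $x$, called a \emph{center} of the triple.
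The action of $G$ on the space of such triples is proper and cocompact.
\item[(V3)] A $\sigma$--connected set of $\rho$--diameter greater than $2t+\sigma$ contains a $t$--separated triple.
\end{enumerate}

For triples $\tau$ and $\tau'$ of distinct boundary points, let $d(\tau,\tau')$ be the distance between their sets of centers.

The next lemma is a form of a well known packing estimate, compare \cite[Lemma~2.3]{BenSch01}.

\begin{lemma}[Few Centers]\label{lemma:centers}
For each $t>0$ there is a $C$ such that, for every finite $Z\subset G$, there are at most $C|Z|$ points at which some triple from $Z$ is $t$--separated.
\end{lemma}
\begin{proof}
Take Gromov products at $1$, and let $\delta>0$ satisfy $(a\cdot c)\geq\min\{(a\cdot b),(b\cdot c)\}-\delta$.
Enumerate $Z$ by choosing $z_1$ arbitrarily and then choosing $z_j$ among the remaining points to minimize $h_j=\max_{i<j}(z_j\cdot z_i)$.
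The sequence $h_2,h_3,\dots$ is nondecreasing.
Let $p_j$ be a vertex of $[1,z_j]$ with $\bigl||p_j|-h_j\bigr|\leq 1$.
We show that if a triple from $Z$ is $t$--separated at $x$ then $x$ is at bounded distance from some $z_j$ or $p_j$.

Two points $z$ and $z'$ of the triple form with $1$ a triple that is $t/2$--separated at $x$.
Put $h=(z\cdot z')$.
Then $x$ is near the points of $[1,z]$ and $[1,z']$ at distance $h$ from $1$.
We may therefore assume $|z|,|z'|>h+3\delta$.

Let $k$ be the last index with $h_k\leq h+3\delta$, or $k=1$ if there is none.
By the choice of enumeration there are $i,j\leq k$ with $(z\cdot z_i)>h+3\delta$ and $(z'\cdot z_j)>h+3\delta$.
It follows that $|(z_i\cdot z_j)-h|\leq 2\delta$.
Since $|z_i|>h+3\delta$ we have $i\neq j$, say $i<j$.
Then $h-2\delta\leq h_j\leq h+3\delta$, so $p_j$ is near $x$.
\end{proof}

If $G$ is one-ended then $\bdry G$ is connected, is locally path connected, and has no cut point \cite{BesMes91,Bow98,Swa96}.

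\begin{lemma}\label{lemma:paths}
Let $G$ be one-ended and let $\Lambda\subset\bdry G$ be closed.
Suppose that, for every set $F\subset\bdry G$ of at most $k$ points, $\Lambda\setminus F$ lies in one component of $\bdry G\setminus F$.
Then for each $s>0$ there is a $\theta>0$ such that, for all such $F$, any two points of $\Lambda\setminus N_s(F)$ are joined by a path in $\bdry G\setminus N_\theta(F)$.
\end{lemma}
\begin{proof}
Fix $F$.
Cover the compact set $\Lambda\setminus N_{s/2}(F)$ by finitely many path connected open sets whose closures miss $F$, and join these by finitely many paths missing $F$.
The union is at positive distance from $F$, and serves for every set close enough to $F$.
The space of possible sets $F$ is compact.
\end{proof}

\subsection{Couplings}
A \emph{coupling} of $G$ and $H$ is a nonzero standard $\sigma$--finite measure space $(\Omega,\mu)$ with a measure preserving action of $G\times H$, such that $H$ and $G$ act freely with fundamental domains $X$ and $Y$ of finite measure.
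For $\omega\in\Omega$ define $f_\omega\from G\to H$ and $f'_\omega\from H\to G$ by
\[(x,f_\omega(x))^{-1}\omega\in X,\qquad (f'_\omega(y),y)^{-1}\omega\in Y.\]
Then $f_{(g,h)\omega}(gx)=hf_\omega(x)$, and similarly for $f'$.
We often drop the subscript $\omega$.
We write $\int_{\Omega/G}$ for the integral of a $G$--invariant function over any fundamental domain for $G$.
The coupling is \emph{integrable} if $X$ and $Y$ can be chosen so that, for all $g\in G$ and $h\in H$,
\[\int_{\Omega/H}d(f(1),f(g))<\infty\quad\text{and}\quad\int_{\Omega/G}d(f'(1),f'(h))<\infty.\]

For measurable $u\geq 0$ on $\Omega$ we have
\begin{equation}\label{eq:unfold}
\int_{\Omega/G}\sum_{g\in G}u(g\omega)=\int_\Omega u=\int_{\Omega/H}\sum_{h\in H}u(h\omega).
\end{equation}
The action of $H$ on $\Omega/G$ preserves a finite measure, so we also have the \emph{mass transport principle}.
If points of $H$ send mass to one another by a rule that is $G$--invariant and $H$--equivariant in $\omega$, then the mass sent by $1$ and the mass received by $1$ have the same integral over $\Omega/G$.

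\begin{lemma}\label{lemma:amenable}
Let $B<H$ be non-amenable.
No $G\times B$--invariant set $\Omega_0\subset\Omega$ of positive measure admits a measurable map $\xi\from\Omega_0\to\bdry G$ that is $G$--equivariant and $B$--invariant.
\end{lemma}
\begin{proof}
By Adams \cite{Ada94} the boundary action is amenable: there are Borel maps $m_n\from\bdry G\to\Prob(G)$ with $\|m_n(g\xi)-gm_n(\xi)\|_1\to 0$ for all $g$ and $\xi$.
Suppose the map $\xi$ exists, and put $p_n(\omega)=(f_\omega)_*m_n(\xi(\omega))\in\Prob(H)$.
For $b\in B$ and $\omega\in Y\cap\Omega_0$, choose $g$ so that $\omega_1=(g,b)\omega\in Y$.
Then
\[\|p_n(\omega_1)-bp_n(\omega)\|_1\leq\|m_n(g\xi(\omega))-gm_n(\xi(\omega))\|_1\to 0.\]
The map $\omega\mapsto\omega_1$ preserves measure.
Thus the averages of $p_n$ over $Y\cap\Omega_0$ are asymptotically $B$--invariant probability measures on $H$, and $B$ is amenable.
\end{proof}

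\subsection{Line Patterns}
A \emph{line} in a hyperbolic group $A$ is the pair of fixed points in $\bdry A$ of an element of infinite order.
We use the same name for a geodesic joining these points.
A \emph{line pattern} $\lines$ is a finite union, possibly empty, of $A$--orbits of lines.
For each $t>0$, only finitely many lines of $\lines$ have endpoints more than $t$ apart.

A \emph{$\sigma$--chain} is a finite sequence in $\bdry A$ in which consecutive points either are at distance at most $\sigma$ or form a line of $\lines$.

\begin{definition}\label{definition:nocutpairs}
The pair $(A,\lines)$ \emph{has no cut pairs} if for each $s>0$ there is a $\theta>0$ with the following property.
For every set $F\subset\bdry A$ of at most two points and every $\sigma>0$, any two points outside $N_s(F)$ are joined by a $\sigma$--chain outside $N_\theta(F)$.
\end{definition}

This is a uniform version of the condition on the decomposition space in \cite{CasMac11}.

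\begin{lemma}\label{lemma:threelines}
If $(A,\lines)$ has no cut pairs and $U$ is a nonempty, proper, clopen subset of $\bdry A$, then at least three lines of $\lines$ have exactly one endpoint in $U$.
\end{lemma}
\begin{proof}
Otherwise let $F$ consist of one endpoint from each such line.
For small $\sigma$, no $\sigma$--chain avoiding $F$ can leave $U$.
As $\bdry A$ is perfect, both $U$ and its complement contain points outside $F$.
\end{proof}

\subsection{The JSJ Tree}
We use Bowditch's tree, with a midpoint added to each edge that joins two non-elementary vertices.
This is also the tree of cylinders of \cite{CasMar17}.

\begin{theorem}[{\cite[Theorem~0.1 and Section~5]{Bow98}}]\label{theorem:jsj}
Let $G$ be a one-ended hyperbolic group whose boundary is not a circle.
Then $G$ acts cocompactly on a tree $T_G$, possibly a point, with quasiconvex vertex stabilizers $G_v$.
Let $\Lambda_v$ be the limit set of $G_v$.
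\begin{enumerate}
\item Each vertex is \emph{two-ended}, \emph{hanging} or \emph{rigid}; the last two kinds have non-elementary stabilizers.
Each edge joins a two-ended vertex $c$ to a hanging or rigid vertex $v$, and $\Lambda_c\subset\Lambda_v$.
Two-ended vertices have finite valence and distinct limit sets.
The neighbors of $v$ thus define a line pattern $\lines_v$ in $G_v$.
\item If $v$ is hanging then $G_v$ acts properly and cocompactly on a convex subset of $\Hy^2$ with nonempty geodesic boundary, and $\lines_v$ is the set of boundary lines.
\item If $v$ is rigid then no set of at most two points of $\bdry G$ separates two points of $\Lambda_v$.
Each component of $\bdry G\setminus\Lambda_v$ has its frontier in a line of $\lines_v$.
\item A homeomorphism $\phi\from\bdry G\to\bdry H$ induces a type preserving isomorphism $T_G\to T_H$ with $\phi(\Lambda_v)=\Lambda_{\phi v}$.
If $v$ is hanging then $\phi$ preserves or reverses the cyclic order on $\Lambda_v$.
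\end{enumerate}
\end{theorem}

\begin{corollary}\label{corollary:rigidvertex}
If $v$ is rigid then $(G_v,\lines_v)$ has no cut pairs.
\end{corollary}
\begin{proof}
Identify $\bdry G_v$ with $\Lambda_v$; the two visual metrics are uniformly equivalent.
Apply Lemma~\ref{lemma:paths} with $k=2$.
Each excursion of a path away from $\Lambda_v$ begins and ends on a single line of $\lines_v$.
Hence a path between points of $\Lambda_v$ contains a $\sigma$--chain between them, for every $\sigma$.
\end{proof}

\section{Boundary Maps}\label{sec:boundary}
In this section $\Omega$ is an integrable coupling of hyperbolic groups $G$ and $H$.
Every statement also holds with the two groups exchanged.

\subsection{Energy}
Fix $p>1$ with $\sum_{h\in H}e^{-p\e|h|}<\infty$.
For $x\in G$ define
\[E_\omega(x)=\sum_{x'\sim x}e^{-p\e\, d(1,[f(x),f(x')])},\qquad\|E_\omega\|=\sum_{x\in G}E_\omega(x).\]
By (V1), $\rho(f(x),f(x'))^p\leq CE(x)$ whenever $x'\sim x$.

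\begin{lemma}\label{lemma:energy}
$\int_{\Omega/G}\|E_\omega\|<\infty$.
\end{lemma}
\begin{proof}
By \eqref{eq:unfold} the integral equals
\[\int_{\Omega/H}\sum_{x'\sim 1}\sum_{h\in H}e^{-p\e\, d(h,[f(1),f(x')])}\leq C\int_{\Omega/H}\sum_{x'\sim 1}\bigl(1+d(f(1),f(x'))\bigr).\qedhere\]
\end{proof}

In particular, almost surely, each finite subset of $H$ meets only finitely many of the geodesics $[f(x),f(x')]$ with $x\sim x'$.
Thus $f$ extends to a proper map of Cayley graphs, as in \cite{Bow17}.

The maps $f$ and $f'$ need not be inverse to one another, and we have no a priori integrability for $f\circ f'$.
They are nevertheless inverse at infinity.
For $y\in H$ put $\Gamma(y)=\bigcup_{y'\sim y}[f'(y),f'(y')]\subset G$.

\begin{lemma}\label{lemma:inverse}
Almost surely, the $\rho$--diameter of $\{y\}\cup f(\Gamma(y))$ tends to zero as $|y|\to\infty$.
\end{lemma}
\begin{proof}
Let $D\subset H$ be the set on which $d(y,ff'(y))$ attains its minimum.
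Order the generators of $H$.
From $y\notin D$, step along the first generator that decreases the distance to $D$, and repeat until reaching $D$.
For $z\in D$ let $V_z$ be the set of points that arrive at $z$.
These sets are connected and partition $H$.
The set $W_z=\bigcup_{y\in V_z}\Gamma(y)$ is connected and contains $f'(z)$.
Put $Z_z=V_z\cup f(W_z)$.

Let each $y\in V_z$ send mass $|\Gamma(y)|$ to $z$.
By mass transport, $|Z_1|$ is integrable over the subset of $\Omega/G$ where $1\in D$.
In particular, all the sets $Z_z$ are almost surely finite.
Next fix $t>0$, and let each $z\in D$ send unit mass to every point at which some triple from $Z_z$ is $t$--separated.
The mass sent is integrable by Lemma~\ref{lemma:centers}.
Hence, almost surely, only finitely many $Z_z$ contain a triple that is $t$--separated at $1$.

Let $z\to\infty$ in $D$.
The sets $V_z$ are disjoint, so they leave every finite set, and by properness so do the sets $W_z$.
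Also $\rho(z,ff'(z))\to 0$, since $d(z,ff'(z))$ is constant on $D$.
As $E(x)\to 0$, the set $Z_z$ is $\sigma_z$--connected with $\sigma_z\to 0$.
By (V3) its $\rho$--diameter tends to zero.
The lemma follows because each $V_z$ is finite.
\end{proof}

\subsection{Reduction to One End}
The ends of $G$ correspond to the components of $\bdry G$.
By Dunwoody \cite{Dun85}, $G$ splits over finite groups with finite or one-ended vertex groups.
We call the conjugates of the one-ended vertex groups the \emph{one-ended factors}.
They are quasiconvex, their limit sets are the components of $\bdry G$ that have more than one point, and each is the stabilizer of its limit set.

\begin{proposition}\label{proposition:ends}
$G$ and $H$ have the same number of ends.
Every one-ended factor of $G$ is integrably measure equivalent to a one-ended factor of $H$.
\end{proposition}
\begin{proof}
The proper maps $f$ and $f'$ induce maps on ends, which are mutually inverse by Lemma~\ref{lemma:inverse}.

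Let $A$ be a one-ended factor of $G$.
Almost every $\omega$ assigns to the limit set of $A$ a component of $\bdry H$, and the assignment is $A$--invariant and $H$--equivariant.
Since $A$ is non-amenable, Lemma~\ref{lemma:amenable} shows that this component is almost never a point.
So it is the limit set of some fixed one-ended factor $B$ on a set $\Omega'$ of positive measure.
The set $\Omega'$ is $A\times B$--invariant, and $h\Omega'\cap\Omega'=\emptyset$ for $h\in H\setminus B$.

Let $\pi\from H\to B$ be a $B$--equivariant closest point projection.
Then $X'=\{\omega\in\Omega'\mid\pi f_\omega(1)=1\}$ is a fundamental domain for $B$ on $\Omega'$, and the associated map $A\to B$ is $\pi\circ f$.
The set $X'$ meets each $H$--orbit at most once, and $\pi$ is coarsely Lipschitz.
Therefore $X'$ has finite measure and $d(\pi f(1),\pi f(a))$ is integrable over it for each $a\in A$.
The other direction is symmetric.
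\end{proof}

\subsection{Continuity at Infinity}
We adapt the classical length--area proof that monotone functions of finite conformal energy are continuous.

\begin{lemma}\label{lemma:capacity}
For each $t>0$ there is a $C$ with the following property.
Let $x\in G$, let $\gamma$ be an edge path in $G$ of $\rho_x$--diameter at least $t$, and let $W=\bigcup_{z\in\gamma}[x,z]$.
Then
\[\min_{z\in\gamma}\rho(f(x),f(z))^p\leq C\sum_{w\in W}e^{-\e d(x,w)/2}E(w).\]
\end{lemma}
\begin{proof}
We may assume that $x=1$ and that the endpoints $z_0$ and $z_1$ of $\gamma$ satisfy $\rho(z_0,z_1)\geq t$.
For $s\in[0,t]$ let $z(s)$ be the first vertex of $\gamma$ with $\rho(z_0,z(s))\geq s$.
By (V1), every $w\in[1,z(s)]$ satisfies $|\rho(z_0,w)-s|\leq Ce^{-\e|w|}$.
So a given $w$ lies on $[1,z(s)]$ for a set of $s$ of measure at most $Ce^{-\e|w|}$.
By the triangle and H\"older inequalities,
\[\rho(f(1),f(z(s)))^p\leq C\sum_{w\in[1,z(s)]}e^{\e|w|/2}E(w).\]
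Integrate over $s$.
\end{proof}

\begin{proposition}\label{proposition:homeo}
If $G$ and $H$ are one-ended then, almost surely, $f_\omega$ extends continuously to a homeomorphism $\phi_\omega\from\bdry G\to\bdry H$.
\end{proposition}
\begin{proof}
Say that $\xi\in\bdry G$ is \emph{related} to $\eta\in\bdry H$ if there is a sequence $x_n\to\xi$ with $f(x_n)\to\eta$.
By Lemma~\ref{lemma:inverse}, $f'$ defines the same relation.
The relation is closed, and every point of either boundary is related to something.
By symmetry, it is enough to show that each $\xi$ is related to only one point.

Let $P$ be the set of points related to $\xi$, and let $P'$ be the closure of the set of points related to some point other than $\xi$.
We claim that $P\cap P'$ has at most one point.

Suppose it contains distinct points $\eta_1$ and $\eta_2$.
By local path connectivity there are disjoint paths $J_1$ and $J_2$ in $\bdry H$ such that $J_i$ joins $\eta_i$ to a point related to some $\zeta_i\neq\xi$.
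Approximate $J_i$ by edge paths in $H$, choosing the endpoints so that their $f'$--images converge to $\xi$ and $\zeta_i$.
Apply $f'$ and fill in geodesics.
This gives edge paths $\gamma_{i,k}$ in $G$ whose endpoints converge to $\xi$ and $\zeta_i$ as $k\to\infty$.
By Lemma~\ref{lemma:inverse}, the sets $f(\gamma_{i,k})$ accumulate only on $J_i$.

Let $x_n\to\xi$ along a geodesic ray.
There is a $t>0$ with $\rho_{x_n}(\xi,\zeta_i)>t$ for all large $n$.
Apply Lemma~\ref{lemma:capacity} at $x_n$ and let $k\to\infty$:
\[\rho(f(x_n),J_i)^p\leq C\sum_{w\in G}e^{-\e d(x_n,w)/2}E(w).\]
The right side tends to zero as $n\to\infty$ because $E$ is summable.
This cannot hold for both $i$, which proves the claim.

The nonempty closed sets $P$ and $P'$ cover $\bdry H$, which is connected and has no cut point.
By the claim, one of them is a single point.
If $P'$ is a single point then $\xi$ is the unique point related to all of $\bdry H$.
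Such a point depends $G$--equivariantly and $H$--invariantly on $\omega$, so by Lemma~\ref{lemma:amenable} it exists only on a null set.
\end{proof}

\section{Rigidity}\label{sec:rigidity}

\subsection{Tame Couplings}
Let $A$ and $B$ be hyperbolic groups.
Let $K_t$ be the set of homeomorphisms $\phi\from\bdry A\to\bdry B$ that carry some $t$--separated triple to a $t$--separated triple.
Put
\[S_t(\phi)=\{x\in A\mid\phi\circ x\in K_t\}.\]
The size of this set measures the distortion of $\phi$ as seen from $1\in B$.

Fix $t_0$, at most the constants $t_*$ of both groups, so that both boundaries contain a $2t_0$--separated triple.
Then $S_{t_0}(\phi)$ is never empty.

\begin{lemma}\label{lemma:oscillation}
If $t\leq t_0$ and $\rho(\phi(a),\phi(b))>t$ then $S_t(\phi)$ contains a point within distance $C$ of $[a,b]$, where $C$ depends only on $A$.
\end{lemma}
\begin{proof}
Choose $c$ with $\phi(c)$ more than $t_0$ from both $\phi(a)$ and $\phi(b)$, and take a center of $(a,b,c)$.
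\end{proof}

\begin{lemma}\label{lemma:hull}
For each $t>0$ there is a $t'>0$ such that, for all $\phi$, every geodesic between points of $S_t(\phi)$ lies in $S_{t'}(\phi)$.
\end{lemma}
\begin{proof}
Otherwise there are $\phi_n\notin K_{1/n}$ and $x_n,x'_n\in S_t(\phi_n)$ joined by a geodesic through $1$.
By (V1) both sequences go to infinity.
Passing to a subsequence, they converge to distinct points $\alpha$ and $\alpha'$, and the graphs of the $\phi_n$ converge to a relation $\mathcal{R}\subset\bdry A\times\bdry B$ that projects onto both factors.
It contains no three pairs that are distinct in both coordinates.

Two points of the triple that witnesses $x_n\in S_t(\phi_n)$ converge to $\alpha$.
So $\mathcal{R}(\alpha)$ has at least two points, and so does $\mathcal{R}(\alpha')$.
Take $(\zeta,\eta)\in\mathcal{R}$ with $\zeta\neq\alpha,\alpha'$.
To avoid three pairs as above we need $\mathcal{R}(\alpha)=\mathcal{R}(\alpha')=\{\eta,\eta'\}$ for some $\eta'$.
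But then $(\alpha,\eta)$, $(\alpha',\eta')$ and any pair with second coordinate outside $\{\eta,\eta'\}$ are three such pairs.
\end{proof}

\begin{definition}
A \emph{boundary coupling} is a coupling $\Omega$ of $A$ and $B$ with a measurable family of homeomorphisms $\phi_\omega\from\bdry A\to\bdry B$ satisfying $\phi_{(a,b)\omega}=b\phi_\omega a^{-1}$.
Write $\mu(K_t)$ for the measure of $\{\omega\mid\phi_\omega\in K_t\}$.
The coupling is \emph{tame} if $\mu(K_t)<\infty$ for all $t>0$.
\end{definition}

By (V2), $K_t$ is covered by finitely many translates $bK_{t_0}a$.
Together with \eqref{eq:unfold} this gives
\begin{equation}\label{eq:compare}
\int_{\Omega/A}|S_t(\phi_\omega)|=\mu(K_t)\leq C_t\,\mu(K_{t_0}),
\end{equation}
where $C_t$ does not depend on the coupling.

\begin{proposition}\label{proposition:tame}
The boundary coupling given by Proposition~\ref{proposition:homeo} is tame.
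\end{proposition}
\begin{proof}
We first find a $t'>0$ such that, for every $\phi\in K_t$, there are paths $J_1$ and $J_2$ in $\bdry G$ of diameter at least $t'$ whose images are at least $t'$ apart.
Take $\theta$ from Lemma~\ref{lemma:paths}, applied to $\Lambda=\bdry H$ with $k=1$ and $s=t/2$.
Cover $\bdry H$ by $N$ path connected open sets of diameter less than $\theta/2$.
Since $\bdry G$ is connected, the preimage of one of them contains a path $J_1$ of diameter at least $t/N$.
Pick $\eta\in\phi(J_1)$.
Two points of the triple that witnesses $\phi\in K_t$ have images outside $N_{t/2}(\eta)$.
Join these images by a path outside $N_\theta(\eta)$, and let $J_2$ be its preimage.

Now let $x\in S_t(\phi_\omega)$.
Applying the above to $\phi_\omega\circ x$ gives two paths of $\rho_x$--diameter at least $t'$.
Each has a subpath whose $\rho_x$--diameter and $\rho_x$--distance from $1\in G$ are both at least $t'/4$.
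Approximate the subpaths by edge paths.
By continuity, one of the edge paths has $f$--image at least $t'/4$ from $f(x)$.
Its vertices $z$ satisfy $(z\cdot 1)_x\leq r$, with $r$ depending only on $t$, and then $(w\cdot 1)_x\leq r$ for all $w\in[x,z]$.
Lemma~\ref{lemma:capacity} gives
\[1\leq C\sum_{\{w\,\mid\,(w\cdot 1)_x\leq r\}}e^{-\e d(x,w)/2}E(w).\]
Sum over $x$.
For fixed $w$, the points $x$ that occur lie in a bounded neighborhood of $[1,w]$, so their total weight is bounded.
Hence $|S_t(\phi_\omega)|\leq C\|E_\omega\|$, and Lemma~\ref{lemma:energy} finishes the proof.
\end{proof}

\subsection{The Mean Distortion Bound}
For the rest of Section~\ref{sec:rigidity}, $(A,\lines)$ and $(B,\lines')$ have no cut pairs.
A homeomorphism is \emph{pattern preserving} if it carries $\lines$ onto $\lines'$, and a boundary coupling is pattern preserving if every $\phi_\omega$ is.

\begin{lemma}\label{lemma:neck}
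There is an $s>0$ such that, for every pattern preserving $\phi\in K_{t_0}$ and all $\alpha,\beta\in\bdry A$, the image of $\bdry A\setminus N_s(\{\alpha,\beta\})$ has diameter greater than $s$.
\end{lemma}
\begin{proof}
Otherwise there are pattern preserving $\phi_n\in K_{t_0}$ and open balls $U_n$ and $V_n$, shrinking to points $\alpha$ and $\beta$, such that the image of $O_n=\bdry A\setminus(U_n\cup V_n)$ shrinks to a point $\eta$.
We pass to subsequences freely and take $n$ large.

Two points of the triple that witnesses $\phi_n\in K_{t_0}$ have images outside $N_{t_0/2}(\eta)$.
One lies in $U_n$ and the other in $V_n$, so $\alpha\neq\beta$.
Consequently, the only line that could join $U_n$ to $V_n$ is $\{\alpha,\beta\}$.

Let $\zeta=\lim\phi_n(\alpha)$ and $F=\{\eta,\zeta\}$, and fix $p\in\bdry B\setminus F$.
Then $p$ lies in $\phi_n(U_n)$ or $\phi_n(V_n)$.
Let $I_n$ be the one of these two sets that does not contain $p$.

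We claim that the sets $I_n$ accumulate only on $F$.
Given $r>0$, there is a $\theta>0$ such that $p$ is joined to every point outside $N_r(F)$ by arbitrarily fine chains outside $N_\theta(F)$.
For large $n$, $N_\theta(F)$ contains $\phi_n(O_n)$ and $\phi_n(\alpha)$.
The preimage of a fine enough chain then cannot pass between $U_n$ and $V_n$.
So $I_n\subset N_r(F)$, as claimed.

Since $I_n$ has a point outside $N_{t_0/2}(\eta)$, we have $\rho(\eta,\zeta)\geq t_0/2$.
The sets $Q_n=I_n\cap N_{t_0/4}(\zeta)$ are nonempty and open, and shrink to $\zeta$.
They are also closed, because near $\zeta$ the disjoint open sets $\phi_n(U_n)$ and $\phi_n(V_n)$ cover $\bdry B$.
A line with exactly one endpoint in $Q_n$ either is $\phi_n(\{\alpha,\beta\})$ or has its other endpoint near $\eta$, in which case it is $\{\eta,\zeta\}$.
This contradicts Lemma~\ref{lemma:threelines}.
\end{proof}

\begin{proposition}[Mean Distortion is Bounded]\label{proposition:apriori}
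For each $t>0$ there is a $C$ such that every tame, pattern preserving boundary coupling of $(A,\lines)$ and $(B,\lines')$ satisfies
\[\mu(K_t)\leq C\bigl(\mu(X)+\mu(Y)\bigr).\]
\end{proposition}
\begin{proof}
By \eqref{eq:compare} we may take $t=t_0$.
Take $s$ from Lemma~\ref{lemma:neck}, and the corresponding $\theta$ from Definition~\ref{definition:nocutpairs} for $(A,\lines)$.
Put $t_1=\min\{t_0,s/7\}$.
For pattern preserving $\phi$, let $T$ be the union of all geodesics between points of $S_{t_1}(\phi)$.
It is connected, and by Lemma~\ref{lemma:hull} it lies in $S_{t_2}(\phi)$ for some fixed $t_2$.
By tameness we may assume it is finite.
For each line $l\in\lines$ whose image has endpoints more than $t_1$ apart, Lemma~\ref{lemma:oscillation} gives a point $x_l\in T$ near $l$.
The number of these lines is finite and independent of $\phi$.

Let $R$ be large.
Call $x\in A$ \emph{exceptional} if one of the following holds:
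\begin{enumerate}
\item Some triple of points of $T$, all at distance greater than $R$ from $x$, is $\theta/4$--separated at $x$.
\item $d(x,x_l)\leq R$ for some $l$.
\end{enumerate}

Let $Z\subset T$ be maximal with pairwise distances greater than $R/2$.
Since $T$ is connected, $|Z|\leq 1+C|T|/R$.
In case (1), replacing each point of the triple by a nearest point of $Z$ moves it at most $Ce^{-\e R/2}$ in the metric $\rho_x$.
So a triple from $Z$ is $\theta/8$--separated at $x$.
By Lemma~\ref{lemma:centers}, the number of exceptional points is at most
\[\frac{C_1}{R}|S_{t_2}(\phi)|+C_R,\]
where $C_1$ is independent of $R$ and neither constant depends on $\phi$.

We claim that there is a finite set $Z_R\subset\bdry A$, independent of $\phi$, such that $\phi(xZ_R)$ contains a $t_1$--separated triple for every non-exceptional $x\in S_{t_0}(\phi)$.

Replacing $\phi$ by $\phi\circ x$, assume $x=1$.
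Since (1) fails and $R$ is large, there is a set $F\subset\bdry A$ of at most two points such that every $x'\in T$ with $|x'|>R$ lies in $N_{\theta/3}(F)$.
Suppose $a,b\in\bdry A\setminus N_{\theta/2}(F)$ have images more than $t_1$ apart, and let $x'\in T$ be near $[a,b]$ as in Lemma~\ref{lemma:oscillation}.
If $|x'|>R$ then by (V1) $x'$ is within $Ce^{-\e R}<\theta/6$ of $a$ or $b$, which is impossible.
So $|x'|\leq R$.
It follows that $\rho(a,b)>\sigma$, for some $\sigma\in(0,\theta/2)$ depending only on $R$.
Since (2) fails, it also follows that $\{a,b\}\notin\lines$.

By Lemma~\ref{lemma:neck}, two points outside $N_s(F)$ have images more than $7t_1$ apart.
Join them by a $\sigma$--chain outside $N_\theta(F)$.
By the previous paragraph the image of the chain is $t_1$--connected, so by (V3) it contains a $3t_1$--separated triple.
Let $Z_R$ be a finite $\sigma$--dense subset of $\bdry A$.
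Moving a point of the chain to a nearest point of $Z_R$ moves its image by at most $t_1$.
This proves the claim.

Let $\mathcal{N}$ be the set of $\omega$ such that $\phi_\omega(Z_R)$ contains a $t_1$--separated triple.
By (V2), $\mathcal{N}$ meets each $B$--orbit in at most $C|Z_R|^3$ points, so $\mu(\mathcal{N})\leq C'_R\,\mu(X)$.
Integrating over $\Omega/A$ and using \eqref{eq:unfold} and \eqref{eq:compare},
\[\mu(K_{t_0})\leq\frac{C_1C_{t_2}}{R}\mu(K_{t_0})+C_R\,\mu(Y)+C'_R\,\mu(X).\]
Take $R>2C_1C_{t_2}$.
Since $\mu(K_{t_0})$ is finite, the first term on the right can be absorbed.
\end{proof}

\subsection{Powers of a Coupling}
A boundary coupling has an inverse, obtained by exchanging the groups and inverting the homeomorphisms.
If $\Omega$ couples $A$ to $B$ and $\Omega'$ couples $B$ to a third group, their composition is $(\Omega\times\Omega')/B$, with homeomorphisms $\phi'_{\omega'}\circ\phi_\omega$.
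The measures of the fundamental domains multiply.

Composition preserves tameness.
Indeed, suppose $\phi'_{\omega'}\circ\phi_\omega\in K_t$ with $t$ small, and translate $(\omega,\omega')$ by an element of $B$ so that the intermediate triple has center $1$.
Both factors then lie in $K_t$.
So $K_t$ has measure at most $\mu(K_t)\mu'(K_t)$ in the composition.

Now fix a tame, pattern preserving boundary coupling $\Omega$ of $(A,\lines)$ and $(B,\lines')$.
Let $\Omega_1$ be the composition of $\Omega$ with its inverse.
It couples $A$ to itself, and we scale it so that both fundamental domains have measure one.
Let $(\Omega_n,\mu_n)$ be its $n$--th power.
Proposition~\ref{proposition:apriori} gives
\begin{equation}\label{eq:powers}
\sup_n\mu_n(K_t)<\infty\quad\text{for every }t>0.
\end{equation}

Let $\mathcal{H}=\Homeo(\bdry A)$, a Polish group.
We also write $A$ for the discrete image of $A$ in $\mathcal{H}$.
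The convolution of left $A$--invariant probability measures on $\mathcal{H}/A$ is defined by $\nu*\nu'=\int\chi_*\nu'\,d\nu(\chi A)$.
It is associative, and weakly continuous in each variable by dominated convergence.
Let $\nu_n$ be the distribution of $\phi_\omega A$, where $\omega$ ranges over a fundamental domain for the source copy of $A$ in $\Omega_n$.
Then $\nu_n$ is the $n$--th convolution power of $\nu_1$.

\begin{lemma}\label{lemma:tight}
The sequence $(\nu_n)$ is tight.
\end{lemma}
\begin{proof}
Let $\kappa>0$.
By Lemma~\ref{lemma:hull}, $\diam S_t(\phi)\leq|S_{t'}(\phi)|$.
By \eqref{eq:powers} and Markov's inequality, there are numbers $D_j$ such that, with $\nu_n$--probability at least $1-\kappa$ for every $n$, we have $\diam S_{1/j}(\phi)\leq D_j$ for all $j\geq 1$.
Call such a $\phi$ \emph{$\kappa$--good}.
The same numbers work for the inverse couplings, since $K_t$ is closed under inversion.

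Let $\mathcal{E}_\kappa$ be the set of $\kappa$--good elements of $K_{t_0}$.
For $\phi\in\mathcal{E}_\kappa$ and $1/j\leq t_0$, the set $S_{1/j}(\phi)$ lies within distance $D_j$ of $1$.
By Lemma~\ref{lemma:oscillation}, $\mathcal{E}_\kappa$ is equicontinuous, hence totally bounded in the uniform metric.
The uniform distance from $a\phi$ to $a'\phi$ equals the uniform distance from $a'a^{-1}$ to the identity, and only finitely many elements of $A$ are close to the identity.
So there is an $M$ such that, for any $\phi$, at most $M$ elements $a\in A$ have $a\phi\in\mathcal{E}_\kappa$.

Put $\kappa'=\kappa/M$.
The set of $\omega\in\Omega_n$ for which $\phi_\omega^{-1}$ is not $\kappa'$--good is invariant under the target copy of $A$, with quotient of measure at most $\kappa'$.
It therefore meets $\{\phi_\omega\in\mathcal{E}_\kappa\}$ in measure at most $\kappa$.
Choose the fundamental domain for the source copy inside $\{\phi_\omega\in K_{t_0}\}$.
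Off a subset of measure $2\kappa$ we then have $\phi_\omega\in\mathcal{E}_\kappa$ and $\phi_\omega^{-1}\in\mathcal{E}_{\kappa'}$.
These conditions define a relatively compact subset of $\mathcal{H}$.
\end{proof}

The next lemma is the idempotent measure argument that goes back to Kawada and It\^o \cite{KawIto40}.

\begin{lemma}\label{lemma:idempotent}
There is a probability measure $m$ on $\mathcal{H}/A$ whose stabilizer $L<\mathcal{H}$ contains $A$ and satisfies $\nu_1(L/A)=1$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lemma:tight}, the averages $\frac{1}{n}\sum_{k\leq n}\nu_k$ have a weak limit point $m$.
It is $A$--invariant and satisfies $m*\nu_1=m$, hence $m*m=m$.

Let $u$ be bounded and continuous on $\mathcal{H}/A$, and put $\bar u(\chi A)=\int u\,d(\chi_*m)$.
Let $\chi$ and $\chi'$ be independent lifts of $m$--distributed cosets.
Since $m*m=m$, the variable $\bar u(\chi\chi'A)$ has the same distribution as $\bar u(\chi A)$, and its conditional expectation given $\chi$ is $\bar u(\chi A)$.
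Comparing second moments, the two variables are almost surely equal.
Letting $u$ range over a countable family that separates measures, we get $\chi'_*m=m$ almost surely.
So $m(L/A)=1$, and now $m*\nu_1=m$ gives $\nu_1(L/A)=1$.
\end{proof}

\subsection{The Rigidity Theorem}

\begin{theorem}[Rigidity Theorem]\label{theorem:rigidity}
Suppose $(A,\lines)$ and $(B,\lines')$ have no cut pairs, and let $\Omega$ be a tame, pattern preserving boundary coupling.
There is a $K$ such that almost every $\phi_\omega$ is the boundary map of a $(K,K)$--quasi-isometry $A\to B$ whose restriction to each line $l\in\lines$ is within distance $K$ of a similarity $l\to\phi_\omega(l)$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lemma:idempotent}, $\phi_{\omega'}^{-1}\phi_\omega\in L$ for almost every pair $(\omega,\omega')$.
So there is a homeomorphism $\psi$ with $\phi_\omega\in\psi L$ almost surely.
Since $b\phi_\omega=\phi_{b\omega}$, we also have $\psi^{-1}B\psi\subset L$.

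Let $\Theta$ be the space of triples of distinct points of $\bdry A$, and define
\[\Delta(\tau,\tau')=\int\arctan d(\chi^{-1}\tau,\chi^{-1}\tau')\,dm(\chi A).\]
This function is $L$--invariant.
Each $\chi$ acts on $\Theta$ by a homeomorphism.
So, by Fatou's Lemma, $\Delta$ is bounded away from $\pi/2$ on compact sets, and $\Delta\to\pi/2$ if $\tau$ stays in a compact set while $\tau'$ leaves every compact set.
Thus, for any subgroup of $L$ acting cocompactly on $\Theta$, a subset of $\Theta\times\Theta$ is relatively compact modulo that subgroup if and only if $\Delta$ is bounded away from $\pi/2$ on it.

Apply this to $A$ and to $\psi^{-1}B\psi$.
We find that each of $d(\tau,\tau')$ and $d(\phi\tau,\phi\tau')$ is bounded in terms of the other, uniformly for $\phi\in L$ and for $\phi\in\psi L$.
As in \cite{Pau96}, fix $\tau_0\in\Theta$ and let $\hat\phi(x)$ be a center of $\phi(x\tau_0)$.
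The map $\hat\phi$ takes centers of any triple uniformly close to centers of its image.
It is uniformly coarsely Lipschitz, and the same construction for $\phi^{-1}$ gives a uniform coarse inverse.
Hence the $\hat\phi$ are uniform quasi-isometries with boundary maps $\phi$, and they respect composition up to uniform error.

It remains to consider a line $l\in\lines$, which we identify isometrically with $\R$.
All error terms below are uniform, since there are finitely many orbits of lines.
Suppose $\chi\in L$ fixes both endpoints of $l$.
After closest point projection, $\hat\chi$ is a uniform, coarsely increasing quasi-isometry of $\R$.

We claim that $\hat\chi$ is uniformly close to a translation.
The elements of $A$ that fix both endpoints are uniformly close to translations, by a coarsely dense set of amounts.
If $\hat\chi(u)-u$ has large oscillation then, after composing with such an element, $\hat\chi$ moves some $u_1$ far to the left and some $u_2$ far to the right.
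Since the maps $\widehat{\chi^n}$ are uniform, for every $n$ we have
\[\widehat{\chi^{n+1}}(u_1)\leq\widehat{\chi^n}(u_1)-1\quad\text{and}\quad\widehat{\chi^{n+1}}(u_2)\geq\widehat{\chi^n}(u_2)+1.\]
The images of $u_1$ and $u_2$ then become arbitrarily far apart, contradicting uniformity.

Now let $\phi=\phi_\omega\in\psi L$.
Choose $h\in B$ of infinite order and bounded translation length that fixes the endpoints of $\phi(l)$, and put $\chi=\phi^{-1}h\phi\in L$.
By the claim, $\widehat{\chi^n}$ is uniformly close to translation by some $c_n$.
Then $c_{n+k}-c_n-c_k$ is bounded, so $c_n=nc+O(1)$ for some $c$.
In the same way $h^n$ translates $\phi(l)$ by $nc'+O(1)$, with $c'\neq 0$.
Therefore $\hat\phi(nc)=\hat\phi(0)+nc'+O(1)$.
Since $\hat\phi$ is a uniform quasi-isometry, $c$ is nonzero and bounded, and $\hat\phi(u)=\hat\phi(0)+(c'/c)u+O(1)$ for all $u$.
\end{proof}

\section{Constructing the Quasi-isometry}\label{sec:assembly}
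Let $\Omega$ be an integrable coupling of one-ended hyperbolic groups $G$ and $H$ whose boundaries are not circles.
By Proposition~\ref{proposition:homeo} and Theorem~\ref{theorem:jsj}, almost every $\phi_\omega$ induces an isomorphism $T_G\to T_H$.

For a vertex $v$, let $X_v$ be the union of the geodesics with both endpoints in $\Lambda_v$, with the metric of the ambient group.
For a two-ended vertex $c$, fix a geodesic $l_c\subset X_c$.
We call the ratio of a similarity its \emph{slope}.

An orbit map $G_v\to X_v$ is a quasi-isometry.
On each line it is at bounded distance from a similarity, because $d(x,g^nx)$ is a linear function of $n\geq 0$ up to bounded error in both spaces.
Only finitely many slopes occur.
The same holds for the convex subset of $\Hy^2$ associated to a hanging vertex.
We therefore pass freely between these models.

\subsection{Rigid Vertices}

\begin{proposition}\label{proposition:slopes}
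There are a constant $K$ and a nonempty $G\times H$--invariant set $\Phi$ of homeomorphisms $\bdry G\to\bdry H$ such that every $\phi\in\Phi$ has the following properties.
\begin{enumerate}
\item For each rigid vertex $v$, the restriction of $\phi$ to $\Lambda_v$ is the boundary map of a $(K,K)$--quasi-isometry $X_v\to X_{\phi v}$.
For each neighbor $c$ of $v$, this quasi-isometry is within distance $K$ of a similarity $l_c\to l_{\phi c}$.
\item The slope $\lambda(\phi,c)$ of this similarity is the same for all rigid neighbors $v$ of $c$.
\end{enumerate}
\end{proposition}
\begin{proof}
We show that both properties hold for almost every $\phi_\omega$.

For rigid vertices $v\in T_G$ and $w\in T_H$, put $\Omega_{v,w}=\{\omega\mid\phi_\omega v=w\}$.
Its quotients by $G_v$ and $H_w$ inject into $\Omega/G$ and $\Omega/H$.
So, if it has positive measure, it is a pattern preserving boundary coupling of $(G_v,\lines_v)$ and $(H_w,\lines_w)$.
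It is tame by Proposition~\ref{proposition:tame}, since triples that are uniformly separated in $\bdry G_v$ or $\bdry H_w$ are uniformly separated in the ambient boundary.
Corollary~\ref{corollary:rigidvertex} and Theorem~\ref{theorem:rigidity} apply.
There are finitely many $G\times H$--orbits of pairs $(v,w)$, so one constant works for all of them.
This proves (1).

Let $v_1$ and $v_2$ be rigid neighbors of $c$, with slopes $\lambda_1(\omega)$ and $\lambda_2(\omega)$.
Let $\tau_i$ be a triple consisting of $\Lambda_c$ and a third point of $\Lambda_{v_i}$.
Choose $g\in G$ of infinite order fixing $v_1$, $v_2$ and both points of $\Lambda_c$, and let $\ell>0$ be its stable translation length.
The function $u(\omega)=d(\phi_\omega\tau_1,\phi_\omega\tau_2)$ is $H$--invariant.
The centers of $g^n\tau_i$ lie near $l_c$ at position $n\ell+O(1)$, and quasi-isometries coarsely preserve centers.
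So for almost every $\omega$, (1) gives
\[u(g^{-n}\omega)=d(\phi_\omega g^n\tau_1,\phi_\omega g^n\tau_2)=n\ell\,|\lambda_1(\omega)-\lambda_2(\omega)|+O(1).\]
The element $g$ preserves the finite measure on $\Omega/H$.
By Poincar\'e recurrence the left side almost never tends to infinity, which proves (2).
\end{proof}

If $c$ has no rigid neighbor, put $\lambda(\phi,c)=1$.
In all cases $\lambda(\phi,c)\in[1/K,K]$, and $\lambda(h\phi g^{-1},gc)=\lambda(\phi,c)$.

\subsection{Hanging Vertices}
The next lemma is a variant of a theorem of Behrstock and Neumann \cite{BehNeu08}; a version with prescribed stretch factors is used in \cite{CasMar17}.
We need arbitrary slopes, so we give a proof.

Let $\Sigma$ and $\Sigma'$ be universal covers of compact oriented hyperbolic surfaces with nonempty geodesic boundary, with deck groups $\Pi$ and $\Pi'$.
In this subsection a \emph{line} is a boundary line, with its boundary orientation, and similarities preserve orientation.

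\begin{lemma}\label{lemma:hanging}
For each $K$ there is a $K'$ with the following property.
Let $\mathcal{M}$ be a $\Pi\times\Pi'$--invariant relation between lines of $\Sigma$ and lines of $\Sigma'$ in which every line occurs, and let $\lambda\from\mathcal{M}\to[1/K,K]$.
Let $j\from l_0\to l'_0$ be a similarity between lines, with slope in $[1/K,K]$.
Then there is an orientation preserving $K'$--bi-Lipschitz homeomorphism $\Sigma\to\Sigma'$ such that:
\begin{enumerate}
\item On $l_0$ it is within $K'$ of $j$.
\item It takes every other line $l$ to a related line $l'$, by a map within $K'$ of a similarity of slope $\lambda(l,l')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Cut both surfaces into right angled hexagons along geodesic \emph{arcs} perpendicular to the boundary, and lift.
Two lines are \emph{adjacent} if an arc joins them.
The lines are cyclically ordered.
The \emph{gap} $(l_1,l_2)$ is the side of the common perpendicular of $l_1$ and $l_2$ that contains the lines between $l_1$ and $l_2$.
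Its \emph{width} is the length of the perpendicular, and its \emph{feet} are the endpoints.

Every gap contains lines of every orbit, and there are finitely many orbits of arcs.
So there is a $D$ such that arcs have length at most $D$, their endpoints are $D$--dense in each line, and:
\begin{itemize}
\item[($\dagger$)] If $l_1$ and $l_2$ are adjacent, the gap $(l_1,l_2)$ contains a line $e$ of any prescribed orbit such that $(l_1,e)$ and $(e,l_2)$ have width at most $D$ and have feet within $D$ of each foot of $(l_1,l_2)$.
\end{itemize}

A \emph{matched gap} consists of gaps $(l_1,l_2)$ in $\Sigma$ and $(l'_1,l'_2)$ in $\Sigma'$, of width at most $D$, and similarities $j_i\from l_i\to l'_i$.
We require $j_i$ to have slope in $[1/K,K]$ and to take the foot on $l_i$ to within $(K+2)D$ of the foot on $l'_i$.

To begin, take a line $n$ adjacent to $l_0$.
By ($\dagger$) there is a related line $n'$ within distance $D$ of $l'_0$, with foot within $2D$ of the $j$--image of the foot of $n$.
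Use $j$ on $l_0$, and on $n$ use the similarity of slope $\lambda(n,n')$ that matches the feet.
This divides $\Sigma$ and $\Sigma'$ into two matched gaps.

We now subdivide a matched gap.
On each $l_i$ choose an endpoint $p_i$ of an arc, inside the gap, at distance between $R$ and $R+D$ from the foot.
Choose an endpoint $p'_i\in l'_i$ of an arc within $D$ of $j_i(p_i)$.
Fix $R$ large enough that, in both surfaces, these two arcs lead to distinct lines inside the gap, in the correct order.
We obtain a cyclically ordered sequence
\[l_1=n_0,\ n_1,\ \dots,\ n_k,\ n_{k+1}=l_2\]
in which consecutive lines are adjacent and the first and last arcs end at $p_1$ and $p_2$.
For the intermediate terms, follow the boundary of the union of the hexagons that meet the perpendicular from $n_1$ to $n_k$.
The number $k$ is bounded.

Do the same in $\Sigma'$.
A sequence can be lengthened by inserting, between two intermediate terms, the third line of the hexagon beyond their arc.
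So we may assume both sequences have the same length.

For $1\leq i\leq k$, use ($\dagger$) to choose $e_i$ in the gap $(n_{i-1},n_i)$ related to $n'_i$, and $e'_i$ in the gap $(n'_i,n'_{i+1})$ related to $n_i$.
Match the following lists term by term:
\[l_1,\,e_1,\,n_1,\,\dots,\,e_k,\,n_k,\,l_2\qquad\text{and}\qquad l'_1,\,n'_1,\,e'_1,\,\dots,\,n'_k,\,e'_k,\,l'_2.\]
Consecutive lines bound gaps of width at most $D$.
The new feet on $l_i$ and $l'_i$ are within $D$ of $p_i$ and $p'_i$, so $j_i$ matches them up to error $(K+2)D$.
On a newly matched line use, in each of its two gaps, the similarity of the prescribed slope that matches the feet.
The matched gap has been divided into new matched gaps and a pair of right angled polygons of bounded diameter with the same number of sides.

Repeat indefinitely.
Only finitely many isometry types of polygon occur.
Hence successive perpendiculars are a definite distance apart, and the polygons tile $\Sigma$ and $\Sigma'$.
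Map corresponding polygons by uniformly bi-Lipschitz homeomorphisms that are affine on the sides.
On each half of a line, the resulting map is uniformly close to the chosen similarity at a coarsely dense set of feet.
The two similarities chosen for a line have the same slope and differ by a bounded amount.
\end{proof}

\subsection{Proof of the Main Theorem}
A similarity $j\from l_c\to l_{c'}$ is \emph{witnessed} by $\phi\in\Phi$ if $\phi c=c'$, the maps $j$ and $\phi$ agree on $\Lambda_c$, and $j$ has slope $\lambda(\phi,c)$.
Note that $\phi$ determines $j$ only up to translation.

\begin{lemma}\label{lemma:extension}
There is a $K_1$ with the following property.
Let $j\from l_c\to l_{c'}$ be witnessed by $\phi$, let $v$ be a neighbor of $c$, and put $w=\phi v$.
There is a $(K_1,K_1)$--quasi-isometry $F_v\from X_v\to X_w$ that induces a bijection $\lines_v\to\lines_w$ and is within $K_1$ of $j$ on $l_c$.
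On every other line of $\lines_v$, it is within $K_1$ of a similarity that has a witness taking $v$ to $w$.
\end{lemma}
\begin{proof}
Suppose $v$ is rigid.
On $l_c$, the quasi-isometry from Proposition~\ref{proposition:slopes} differs from $j$ by a translation, up to error $K$.
The elements of $H$ that fix $w$ and both ends of $l_{c'}$ act cocompactly on $X_{c'}$.
Compose with such an element $h$ to make the translation bounded.
Then $h\phi$ is a witness for all the other lines.

Suppose $v$ is hanging.
The groups $G_v$ and $H_w$ are virtually free, so they have finite index subgroups $\Pi$ and $\Pi'$ that are deck groups of surfaces $\Sigma$ and $\Sigma'$ as in Lemma~\ref{lemma:hanging}.
Orient these so that $\phi$ preserves the cyclic order.
Let $\mathcal{M}$ consist of the pairs $(ge,h\phi e)$, where $e$ is a neighbor of $v$, $g\in\Pi$ and $h\in\Pi'$.
Choose one such expression for each pair, and prescribe the slope that corresponds to $\lambda(\phi,e)$ in the metrics of $X_v$ and $X_w$.
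An orientation preserving similarity with this slope is witnessed by $h\phi g^{-1}$.
Apply Lemma~\ref{lemma:hanging}.

In both cases the constants are uniform, because the trees have finitely many orbits of vertices and edges.
\end{proof}

\begin{proposition}\label{proposition:oneended}
$G$ and $H$ are quasi-isometric.
\end{proposition}
\begin{proof}
If $T_G$ is a point then it is a rigid vertex, and Proposition~\ref{proposition:slopes} applies.

Otherwise choose a two-ended vertex $c$, an element $\phi\in\Phi$, and a similarity $j_c$ witnessed by $\phi$.
Match each neighbor $v$ of $c$ with $\phi v$, and take $F_v$ from Lemma~\ref{lemma:extension}.
This matches the remaining neighbors $e$ of $v$ with the remaining neighbors of $\phi v$.
It also provides a similarity $j_e$ for each of them, with a witness that takes $v$ to its match.
Use that witness to match the other neighbors of $e$, and continue outward.
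Each $j_e$ is an exact similarity, so errors do not accumulate.

For a two-ended vertex $c$, let $F_c$ be closest point projection to $l_c$ followed by $j_c$.
We have constructed an isomorphism $\iota\from T_G\to T_H$ and uniform quasi-isometries $F_v\from X_v\to X_{\iota v}$.
If $c$ is adjacent to $v$ then $F_c$ and $F_v$ are uniformly close on $X_c$.

Let $\mathcal{X}_G$ be the graph with vertices $(v,x)$, for $v\in T_G$ and $x\in X_v$.
Join $(v,x)$ to $(v',x')$ if $v$ and $v'$ are equal or adjacent and $d(x,x')\leq r$.
For large $r$ this graph is connected.
The group $G$ acts freely on its vertices with finitely many orbits.
Hence each $x$ lies in finitely many $X_v$, the graph is locally finite, and it is quasi-isometric to $G$.
Define $\mathcal{X}_H$ in the same way.

Consider the map $(v,x)\mapsto(\iota v,F_v(x))$.
It sends adjacent vertices to pairs whose first coordinates are equal or adjacent and whose second coordinates are at bounded distance.
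There are finitely many $H$--orbits of such pairs, so the map is Lipschitz.
Coarse inverses of the $F_v$ give a Lipschitz coarse inverse.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Finiteness and amenability are invariants of measure equivalence.
So if one of the groups is finite or two-ended then so is the other, and we may assume both are non-elementary.
By Proposition~\ref{proposition:ends} they have the same number of ends.

Suppose they are one-ended.
By Proposition~\ref{proposition:homeo} their boundaries are homeomorphic.
If the boundaries are circles then both groups are quasi-isometric to $\Hy^2$ \cite{Tuk88,Gab92,CasJun94}.
Otherwise apply Proposition~\ref{proposition:oneended}.

Suppose they have infinitely many ends.
By Proposition~\ref{proposition:ends} and the one-ended case, their one-ended factors have the same set of quasi-isometry types.
Papasoglu and Whyte \cite{PapWhy02} show that two accessible, infinitely ended groups with this property are quasi-isometric.
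\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Groups with Homeomorphic Boundaries}
Consider the three groups $\left<a,b,t\mid t^{-1}ut=v\right>$, where $(u,v)$ is one of
\[(a,\ aba^{-1}b^{-2}),\qquad(ab,\ a^2b^{-2}),\qquad(ab^2,\ a^2b^{-1}).\]
Cashen and Martin \cite[Example~1.1]{CasMar17} show that these hyperbolic groups have homeomorphic boundaries, but that their stretch factors prevent any two from being quasi-isometric.
By the Main Theorem, no two of them are integrably measure equivalent.

\subsection{Graphs of Free Groups}
Let $G$ be a one-ended hyperbolic group whose JSJ decomposition has only virtually free vertex groups, none of them hanging.
Shepherd and Woodhouse \cite{SheWoo22} prove that every group quasi-isometric to $G$ is abstractly commensurable to $G$.
Commensurable groups are integrably measure equivalent, so we obtain:

\begin{corollary}
A hyperbolic group is integrably measure equivalent to such a group $G$ if and only if it is abstractly commensurable to $G$.
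\end{corollary}

\subsection{The Hypotheses are Necessary}
Shalom \cite[Theorem~3.6]{Sha00} shows that uniform and non-uniform lattices in $\mathrm{SO}(n,1)$ are $L^p$ measure equivalent for all $p<n-1$; see \cite{DKLT} for this formulation.
For $n=2$ this couples a closed surface group to a free group for every $p<1$, so the exponent in the Main Theorem cannot be lowered.
For $n=3$ it gives an integrable coupling between a hyperbolic group and a group containing $\mathbb{Z}^2$, so both groups must be assumed hyperbolic.

The converse of the Main Theorem is also false.
If $M$ is a closed hyperbolic $4$--manifold then $\pi_1M*F_2$ and $\pi_1M*F_3$ are quasi-isometric \cite{PapWhy02}.
Their $\ell^2$--Betti numbers are not proportional, so they are not measure equivalent \cite{Gab02}.

\end{document}
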